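# A double-loop method with sublinear pass complexity for exact maximum matching in general graph streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper lowers the number of passes that a semi-streaming algorithm needs to find an exact maximum matching in a general graph. For bipartite graphs on $n$ vertices, $n^{1-\Omega(1)}$ passes are known to suffice. For non-bipartite graphs, to our knowledge, no such bound was known. We give a randomized polynomial-time algorithm that uses $O(n\log^2 n)$ bits of memory and $O(n^{6/7}\log^3 n)$ passes. It also returns the Gallai–Edmonds decomposition, which certifies optimality. The design resembles the double-loop method of Lin and Xu for problems with one expensive and one cheap oracle. A pass is the expensive oracle, and an inner loop works on stored edges until a computable stationarity test holds. To decide which edges to store, we show that a few nearly maximum matchings predict where Edmonds' blossom search will go whenever that search is slow.

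**Keywords:** semi-streaming algorithm, maximum matching, non-bipartite graph, pass complexity, double-loop method

## 1. Introduction

We study the maximum matching problem

$$
\nu=\max\{|M| : M\subseteq E \text{ is a matching}\}, \tag{1.1}
$$

where $G=(V,E)$ is a simple undirected graph on $n$ vertices that need not be bipartite. The graph is given in the semi-streaming model [11]. Its edges can be read only in sequential passes, in arbitrary order, and the algorithm has $\tilde O(n)$ bits of memory. Here $\tilde O$ hides powers of $\log n$. We want an exact solution of (1.1), and we measure an algorithm by its *pass complexity*, the number of passes it makes.

Simulating the classical augmenting-path algorithms takes $\tilde O(n)$ passes. For bipartite graphs, Assadi, Jambulapati, Jin, Sidford and Tian [3] reduced this to $n^{3/4+o(1)}$, answering a question raised in [18]. We ask whether a polynomial saving is also possible in general graphs, and we show that it is.

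### 1.1. In-memory subproblems

Lin and Xu [17] minimize a sum of convex functions in which one term is much more expensive to query than the others. Their outer loop queries the expensive term and freezes a model of it. Their inner loop uses only the cheap terms and ends when a computable measure of stationarity is small. The two kinds of queries are then bounded separately. Gradient sliding [16] separates them in a similar way, but fixes the length of the inner loop in advance.

We apply this separation to (1.1), treating a pass as the expensive query and access to a stored edge as the cheap one. Our inner loop also ends on a computable stopping test. We do not use momentum.

The difficulty is to choose $\tilde O(n)$ edges on which the inner loop can make substantial progress. Edmonds' search [9] moves from each newly discovered vertex to its neighbors, so it may need a new pass after every step. To avoid this, we must store edges at vertices that have not been discovered yet.

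### 1.2. Contributions

Our main result, Theorem 6.1, solves (1.1) with

$$
O\big(n^{6/7}\log^3 n\big)\ \text{passes}\qquad\text{and}\qquad O\big(n\log^2 n\big)\ \text{bits}. \tag{1.2}
$$

The proof rests on a dichotomy. If a pass of the search discovers many vertices, it has made enough progress. If it discovers few, then the state of the search is almost a certificate of optimality. In that case every nearly maximum matching has few edges leaving the region where the search has recently been active.

We therefore compute several nearly maximum matchings in advance and group the vertices into small *pages* along their edges. The active region splits few pages. Once the search touches a page, it pays to store edges for all vertices of that page.

**Summary of contributions.**

- We approximate maximum matching in general graphs within a factor $1-\varepsilon$ using $O(\varepsilon^{-1}\log^2 n)$ passes and $O(n\log^2 n)$ bits, for every $\varepsilon\ge 1/n$. The memory does not depend on $\varepsilon$, which matters because we take $\varepsilon$ polynomially small.
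- We construct the pages and give a double-loop version of Edmonds' search that uses them. The same pages serve for all augmentations.
- We combine these to obtain (1.2). To our knowledge, this is the first semi-streaming algorithm for exact matching in general graphs with $n^{1-\Omega(1)}$ passes.

### 1.3. Notation

By adding isolated vertices, we assume that $n=K^7$ for an integer $K\ge2$. This increases $n$ by at most a constant factor. We write $L=\log_2 n$ and $(a)_+=\max\{a,0\}$. For $Z\subseteq V$, $\delta(Z)$ is the set of edges with exactly one endpoint in $Z$. A vertex is *exposed* by a matching if no edge of the matching contains it. The symbol $\triangle$ denotes symmetric difference.

## 2. Literature review

For bipartite graphs with $m$ edges, Liu, Song, Zhang, Zhang and Zhou [18] find an exact matching in $\tilde O(\sqrt m)$ passes by an interior point method. The $n^{3/4+o(1)}$-pass algorithm of [3] is the closest work to ours. It computes a $(1-\varepsilon)$-approximation in $\tilde O(1/\varepsilon)$ passes and $\tilde O(n)$ space, and then finds the remaining augmenting paths by directed reachability. Hoppenworth, Li, Mahabadi and Tarnawski [15] recently solved reachability in $n^{1/3+o(1)}$ passes, which turns the same scheme into an $n^{2/3+o(1)}$-pass algorithm. Van den Brand, Song and Weng [5] compute minimum-cost flows in $\tilde O(\sqrt n)$ passes with $\tilde O(n^{3/2})$ space.

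We take from [3] the plan of approximating first and augmenting afterwards. Both of its stages, however, use bipartiteness. The first solves a linear program without odd-set constraints. The second needs every augmenting walk to contain an augmenting path, which fails in general graphs. Our bound does not improve on these results for bipartite graphs.

Approximate matching in general graphs was first obtained by McGregor [20], and with $\mathrm{poly}(1/\varepsilon)$ passes by Fischer, Mitrović and Uitto [12]. Terao [21] and Chen [7] achieve $O(\varepsilon^{-2})$ passes deterministically. Ahn and Guha [1] and Assadi [2] use $O(\varepsilon^{-1}\log n)$ passes, but their memory bounds grow at least linearly in $1/\varepsilon$. None of these gives sublinear passes and near-linear memory at the accuracy $\varepsilon=n^{-6/7}$ that we need. On the other side, Guruswami and Onak [14] show that exact matching requires $\Omega(\log n/\log\log n)$ passes.

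Several of our tools have precedents. Section 3 belongs to the sample-and-solve approach of Clarkson [8] and of [1, 2], and its union bound over laminar covers is the one used in [2]. The difference is that fixed random thresholds replace multiplicative weights, so no history has to be stored. Section 4 turns a tree with few crossings into an ordering with few crossings, as Chazelle and Welzl [6] do for range searching. The individual steps of the search in Section 5 are those of Edmonds [9].

## 3. Approximate matching with random thresholds

In this section each edge has a weight $w_e\in[0,1]$ that can be computed when the edge arrives. Fix $\varepsilon\in[1/n,1]$ and set

$$
\rho=1+\lceil 5L\rceil,\qquad \tau=\frac{1}{\lceil(\rho+2)/\varepsilon\rceil},\qquad k=2\lceil 6nL\rceil,\qquad \bar w_e=\tau\lfloor w_e/\tau\rfloor .
$$

Since $n\ge128$, we have $1/\tau\le n^2$.

A *cover* $\pi=(y,z)$ assigns a number $y_v\ge0$ to each vertex and a number $z_B\ge0$ to each odd set $B\subseteq V$ with $|B|\ge3$. Define

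$$
\pi(uv)=y_u+y_v+\sum_{B\ni u,v}z_B,\qquad \operatorname{val}(\pi)=\sum_v y_v+\sum_B\frac{|B|-1}{2}\,z_B .
$$

For every set $N$ of disjoint pairs of vertices,

$$
\sum_{e\in N}\pi(e)\le\operatorname{val}(\pi). \tag{3.1}
$$

A cover is *compact* if the support of $z$ is laminar, all entries are multiples of $\tau/2$, and $\operatorname{val}(\pi)\le n/2$. We use the weighted blossom algorithm in the following form.

**Fact 3.1** ([10]; see also [13]). *Let a graph on $V$ have weights $c_e\in[0,1]$ that are multiples of $\tau$. Edmonds' algorithm finds in polynomial time a matching $M$ and a compact cover $\pi$ with $\pi(e)\ge c_e$ for all edges and $\operatorname{val}(\pi)=c(M)$. Apart from read access to the weights, it keeps only a matching, an alternating forest, nested blossoms and dual variables, which take $O(n\log n)$ bits.*

Each edge receives a random *rank* $r_e\in\{1,\dots,\rho\}$ with

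$$
\Pr[r_e\le i]=2^{i-\rho},\qquad i=1,\dots,\rho. \tag{3.2}
$$

The ranks are $k$-wise independent. To generate them, evaluate a random polynomial of degree less than $k$ over the field with $2^{\rho-1}$ elements at the name of $e$. Read the value as $\phi_e\in\{1,\dots,2^{\rho-1}\}$ and put $r_e=1+\lceil\log_2\phi_e\rceil$. The polynomial takes $O(n\log^2n)$ bits.

A cover is *feasible* if $\pi(e)\ge\bar w_e-\tau r_e$ for all $e\in E$. Its *nearly tight* edges are

$$
H(\pi)=\{e\in E:\ \pi(e)<\bar w_e-\tau(r_e-1)\}.
$$

**Algorithm 1:** $\mathrm{Approx}(w,\varepsilon)$

1. Draw the ranks. Let $M=\emptyset$, and let $\pi$ have $y\equiv1/2$ and $z\equiv0$.
2. While $\operatorname{val}(\pi)>\bar w(M)+\tau$:
   - (a) Store $H(\pi)$ in one pass. Abort if it reaches $16k$ edges.
   - (b) Apply Fact 3.1 to $H(\pi)$ with weights $\bar w$, obtaining $\hat M$ and $\hat\pi$. If $\bar w(\hat M)>\bar w(M)$, set $M=\hat M$.
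   - (c) Let $\bar\pi=(1-\tau)\pi+\tau\hat\pi$.
   - (d) Apply Fact 3.1 to the complete graph with weights $\min\{1,\tau\lfloor\bar\pi(uv)/\tau\rfloor\}$, and replace $\pi$ by the resulting cover.
3. Return $M$.

Step 2(d) makes the cover compact again. It needs no pass, because its weights are computed on demand from two compact covers.

### 3.1. Convergence analysis

We first show that the nearly tight edges fit in memory.

**Lemma 3.2.** *With probability at least $1-2n^{-3}$, every feasible compact cover $\pi$ has $|H(\pi)|<16k$.*

*Proof.* By (3.2), with probability at least $1-n^{-3}$ no edge has rank $1$.

Fix a compact cover $\pi$ and let $a_e=\lceil(\bar w_e-\pi(e))/\tau\rceil$. Then $\pi$ is feasible exactly when $r_e\ge a_e$ for all $e$, and $e\in H(\pi)$ exactly when $r_e\le a_e$. Among the edges with $2\le a_e\le\rho$, let $X$ count those with $r_e<a_e$, and let $Y$ count those with $r_e=a_e$. If $\pi$ is feasible and no rank equals $1$, then $X=0$ and $|H(\pi)|=Y$. By (3.2), $X$ and $Y$ have the same mean $\mu$.

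We use the following bound of Bellare and Rompel [4]. If $k\ge4$ is even, a sum of $k$-wise independent $[0,1]$-valued variables with mean $\mu$ deviates from $\mu$ by at least $t$ with probability at most $8\big((k\mu+k^2)/t^2\big)^{k/2}$. When $\mu\ge8k$, apply it to $X$ with $t=\mu$. When $\mu<8k$, apply it to $Y$ with $t=8k$. In both cases,

$$
\Pr[X=0\text{ and }Y\ge16k]\le 8\,(9/64)^{k/2}\le 8\cdot2^{-k}\le 8n^{-12n}.
$$

A compact cover is described by a forest with at most $2n$ nodes. Each node has a parent pointer and one of at most $n^3+1$ values. So there are at most $(2n(n^3+1))^{2n}\le n^{10n}$ compact covers, and a union bound finishes the proof. ∎

The next lemma relates two consecutive iterates.

**Lemma 3.3.** *The cover $\pi$ in Algorithm 1 is always feasible. Each completed iteration reduces $\operatorname{val}(\pi)-\bar w(M)$ to at most $1-\tau$ times its previous value.*

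*Proof.* The initial cover is feasible. Suppose that $\pi$ is feasible.

If $e\in H(\pi)$, then $\hat\pi(e)\ge\bar w_e$, and so $\bar\pi(e)\ge\bar w_e-\tau r_e$. If $e\notin H(\pi)$, put $\theta=\bar w_e-\tau(r_e-1)\le1$. Then

$$
\bar\pi(e)\ge(1-\tau)\theta\ge\theta-\tau=\bar w_e-\tau r_e .
$$

The number $\bar w_e-\tau r_e$ is a multiple of $\tau$ and is at most $1$. Hence step 2(d) preserves this lower bound.

By Fact 3.1, the value of the new cover is the weight of a matching under weights that are at most $\bar\pi$. By (3.1), it is at most $\operatorname{val}(\bar\pi)=(1-\tau)\operatorname{val}(\pi)+\tau\bar w(\hat M)$. The new matching is at least as heavy as both $\hat M$ and the old $M$, which gives the second claim. ∎

**Theorem 3.4** (Pass complexity of approximate matching). *Algorithm 1 uses $O(\varepsilon^{-1}\log^2n)$ passes, $O(n\log^2n)$ bits and polynomial time. It aborts with probability at most $2n^{-3}$. Whenever it does not abort, its output satisfies*

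$$
w(M)\ge w(N)-\varepsilon|N|\qquad\text{for every matching }N. \tag{3.3}
$$

*Proof.* The initial gap is $n/2$, so Lemma 3.3 bounds the number of iterations by $\lceil\tau^{-1}\ln(n/\tau)\rceil=O(\varepsilon^{-1}\log^2n)$. The algorithm stores the polynomial, at most $16k$ edges, and a constant number of matchings and compact covers. The probability of aborting is bounded by Lemmas 3.2 and 3.3.

At termination, (3.1) and feasibility give

$$
w(M)\ge\operatorname{val}(\pi)-\tau\ge\bar w(N)-\tau\rho|N|-\tau\ge w(N)-\tau(\rho+2)|N|
$$

for every nonempty matching $N$. Since $\tau(\rho+2)\le\varepsilon$, this proves (3.3). ∎

## 4. Partition of the vertices into pages

In this section we build a partition that nearly respects every set of the following kind.

**Definition 4.1** (Thin set). *A set $Z\subseteq V$ is* thin *if every matching $N$ of $G$ satisfies*

$$
|N\cap\delta(Z)|\le4(\nu-|N|)+5K^2 .
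$$

Given a forest $\mathcal F$ on $V$, call an edge *external* if its endpoints lie in different trees. Let $x(N)$ be the number of external edges in $N$.

**Algorithm 2:** $\mathrm{Pages}$

1. Let $\mathcal F$ be the forest on $V$ with no edges.
2. Set $w_e=(1+K^{-4})/2$ for external edges and $w_e=1/2$ for all other edges. Compute $N=\mathrm{Approx}(w,K^{-5})$ with fresh ranks.
3. If $x(N)\ge K^6$, add the edges of $N$ to $\mathcal F$ one at a time, skipping those that close a cycle, and return to step 2.
4. List the vertices of each tree in depth-first preorder. Cut each list into consecutive blocks of $K^2$ vertices, of which the last may be shorter. These blocks are the *pages*.

Assume in this section that no call aborts. Since every matching has at most $n/2$ edges, (3.3) shows that the matching $N$ in step 2 satisfies

$$
|N|+K^{-4}x(N)\ \ge\ |N'|+K^{-4}x(N')-K^2\qquad\text{for every matching }N'. \tag{4.1}
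$$

**Lemma 4.2.** *Let $N_1,\dots,N_J$ be the matchings added in step 3. Then $J\le KL$ and $\sum_j(\nu-|N_j|)\le2K^3L$.*

*Proof.* Let $x_j\ge K^6$ be the value of $x(N_j)$ when $N_j$ is computed. Consider $\Phi=\sum_v\log_2|T(v)|$, where $T(v)$ is the vertex set of the tree containing $v$. We always have $0\le\Phi\le nL$.

For each external edge of $N_j$, choose the endpoint in the smaller of its two trees. The tree of that endpoint at least doubles when $N_j$ is added. The chosen endpoints are distinct, so $\Phi$ grows by at least $x_j$. Hence $\sum_jx_j\le K^7L$ and $J\le KL$.

Taking $N'$ maximum in (4.1) gives $\nu-|N_j|\le K^{-4}x_j+K^2\le2K^{-4}x_j$. Summing over $j$ proves the second bound. ∎

A set $Z$ *splits* a page if the page has vertices both inside and outside $Z$.

**Theorem 4.3** (Properties of the pages). *Algorithm 2 uses $O(K^6L^3)$ passes and $O(nL^2)$ bits. Its final forest and pages have the following properties.*

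1. *Every thin set splits at most $26K^3L$ pages.*
2. *Every matching of size at least $\nu-K^2$ has at most $3K^6$ external edges.*
3. *A path with $t$ external edges meets at most $K^5+t+1$ pages.*

*Proof.* There are at most $KL+1$ calls to Algorithm 1, each with $O(K^5L^2)$ passes. Only $\mathcal F$ is kept between calls.

(1) A split page contains two vertices that are consecutive in the preorder and lie on different sides of $Z$. The part of the depth-first traversal between their first visits crosses $\delta(Z)$. These parts are disjoint, and the traversal uses each edge of $\mathcal F$ twice. By Lemma 4.2, the number of split pages is therefore at most

$$
2|\mathcal F\cap\delta(Z)|\le2\sum_{j=1}^J|N_j\cap\delta(Z)|\le2\,(8K^3L+5K^3L).
$$

(2) The last matching $N$ computed has $|N|\le\nu$ and $x(N)<K^6$. If $|N'|\ge\nu-K^2$, then (4.1) gives $K^{-4}x(N')\le3K^2$.

(3) There are at most $K^5$ pages with $K^2$ vertices. The path meets at most $t+1$ trees, and each tree has at most one shorter page. ∎

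## 5. Double-loop blossom search

In this section we are given a matching $M$ with $|M|\ge\nu-K$, together with the pages. We either augment $M$ or prove that it is maximum.

We first recall Edmonds' search. A *state* partitions $V$ into the *outer* vertices $D$, the *inner* vertices $A$ and the *unreached* vertices $C$. The set $D$ is further partitioned into odd sets called *blossoms*, which may be singletons.

The blossoms and inner vertices are the nodes of a rooted *search forest*. Its roots are blossoms, and the children of a blossom are inner vertices. Each inner vertex has exactly one child, the blossom containing its mate. Initially the exposed vertices are singleton roots, and all other vertices are unreached.

An edge is *live* if it joins an outer vertex to an unreached vertex, or joins two different blossoms. A live edge $uv$ with $u$ outer is *processed* by one of three steps.

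- **Grow.** If $v$ is unreached, it becomes an inner child of the blossom of $u$. Its mate becomes a singleton blossom below it.
- **Shrink.** If $v$ is outer and in the same tree, all nodes on the tree path between the two blossoms are merged into one blossom. The top node of this path is a blossom. The merged blossom takes its place and inherits the remaining children of the merged nodes.
- **Augment.** If $v$ is outer and in another tree, the search ends with a larger matching.

**Fact 5.1** ([9]; see also [19]). *The following hold for any order of processing.*

1. *The matching $M$ consists of $(|B|-1)/2$ edges inside each blossom $B$, one edge from each inner vertex to its child, and a perfect matching of $C$.*
2. *Each outer vertex is the end of an even alternating path from an exposed vertex.*
3. *At an augment step, the union of $M$ and the processed edges contains an augmenting path.*
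4. *If no edge is live, then $M$ is maximum and $(D,A,C)$ is the Gallai–Edmonds decomposition.*

A grow step increases $|D|$ by one. A shrink step that merges $j+1$ blossoms increases it by $j\ge1$. So at most $n+1$ edges are processed, and we store them all.

Outer vertices stay outer, blossoms only merge, and $C$ only shrinks. This gives a monotonicity property that we use repeatedly:

> **(M)** If an edge is live, and all its outer endpoints were already outer in an earlier state, then it was live in that state, with the same outer endpoints.

A *frontier* of a state is a set of outer vertices that meets every live edge. A *sweep* is one pass in which each arriving edge is processed if it is live at that moment.

The vertices that become outer during a sweep form a frontier at its end. Otherwise some edge that is live at the end would, by (M), have been live throughout the sweep. But no edge is live immediately after its turn in the sweep.

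The outer loop of our method performs sweeps and calls an inner loop when a sweep achieves little. An augment step in either loop ends the whole search.

**Algorithm 3:** $\mathrm{Search}(M)$

Repeat the following *iteration*.

1. Perform a sweep, and let $S$ be the set of vertices that became outer in it.
2. If $S=\emptyset$, return $M$ and $(D,A,C)$.
3. If $|S|<K^2$, the iteration is *slow*, and we do the following.
   - (a) If no epoch has started, or if $|D\setminus D_0|\ge K^5$, start a new *epoch* by setting $D_0=D$ and $S_0=S$.
   - (b) Declare *open* the pages that meet $D\setminus D_0$. Let $U$ consist of $S_0$ and all vertices of open pages that lie outside $D_0$. Let $W=D_0\cup U$.
   - (c) Call $\mathrm{Settle}(U,W)$.

During the inner loop, $U$ and $W$ are fixed. An edge is *pending* if it is live and all its outer endpoints lie in $W$. The absence of pending edges is our stationarity condition.

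**Algorithm 4:** $\mathrm{Settle}(U,W)$

Repeat the following *round* until a round processes no edge.

1. Keep the state fixed and make one pass, building a new list for each $u\in U$. An edge $uv$ has *target* $v$ if $v\in C$. It has as its target the blossom of $v$ if $v\in D\cap W$. Add $uv$ to the list of $u$ if it has a target not yet represented there and the list has fewer than $2K^2$ edges.
2. While some listed edge is pending, process it.

### 5.1. Properties of the search

The first lemma says that a state with few live edges constrains every large matching.

**Lemma 5.2.** *Consider a state and a matching $N$. Suppose that $N$ has $\ell$ live edges and exposes $m$ vertices of $A\cup C$. Then*

$$
m+|N\cap\delta(C)|+\sum_B\big(|N\cap\delta(B)|-1\big)_+\ \le\ 2\big(\ell+|M|-|N|\big), \tag{5.1}
$$

*where the sum is over all blossoms.*

*Proof.* Write $m=m_A+m_C$ according to where the exposed vertices lie. Every edge of $N$ that is not live meets $A$, lies inside $C$, or lies inside a blossom.

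At most $|A|-m_A$ edges of $N$ meet $A$. At most $(|C|-m_C-|N\cap\delta(C)|)/2$ lie inside $C$. Since a blossom $B$ is odd, at most $\big(|B|-1-(|N\cap\delta(B)|-1)_+\big)/2$ lie inside $B$.

Add these bounds and use $|M|=|A|+|C|/2+\sum_B(|B|-1)/2$, which follows from Fact 5.1(1). ∎

The second lemma limits the blossoms that can absorb old inner vertices.

**Lemma 5.3.** *Let a state with sets $(D_0,A_0,C_0)$ be followed by grow and shrink steps, and let $S_0\subseteq D_0$. Suppose that every edge processed in these steps has, at that moment, an outer endpoint outside $D_0\setminus S_0$. Then every resulting blossom that meets $A_0$ also meets $S_0$.*

*Proof.* Call a node of the search forest *fresh* if all its vertices lie in $C_0$. We maintain three invariants.

- (a) The children of a fresh node are fresh.
- (b) Every fresh node has a parent, which is either fresh or a blossom meeting $S_0$.
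- (c) A blossom that is not fresh and does not meet $S_0$ is a blossom of the initial state.

They hold initially, when no node is fresh. Consider a step, and let $u\notin D_0\setminus S_0$ be an outer endpoint of the processed edge. By (c), the blossom of $u$ is fresh or meets $S_0$. A grow step attaches two fresh nodes below this blossom, so it preserves the invariants.

For a shrink step, let $B$ be the top node of the merged path. If $B$ is fresh, then by (a) all merged nodes and their children are fresh. The new blossom is fresh and has the parent of $B$, so the invariants persist.

Now suppose that $B$ is not fresh. Either the blossom of $u$ meets $S_0$, or it is fresh. In the second case, by (b), the first non-fresh node on the way up to $B$ meets $S_0$. In both cases the new blossom meets $S_0$. Its parent, if it has one, is not fresh by (a). So the invariants persist again.

A blossom that meets $A_0$ is neither fresh nor a blossom of the initial state. By (c), it meets $S_0$. ∎

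### 5.2. Complexity of the inner loop

Call a completed round of Algorithm 4 *quiet* if it increases $|D|$ by less than $K^2$.

**Lemma 5.4.** *If an edge is pending at the end of a quiet round, then both its endpoints were inner at the start of that round.*

*Proof.* First, every pending edge has an outer endpoint in $U$. This is clear if it has an outer endpoint outside $D_0$. Otherwise, by (M), it was live at the start of the epoch, so one of its outer endpoints lies in the frontier $S_0\subseteq U$.

Next, let $u\in U$ be outer at the end of the round. We show that its list is not full. No listed edge is pending at that time. Hence each unreached target of $u$ has left $C$, and each blossom target of $u$ is now contained in the blossom of $u$.

Suppose that the round increased $|D|$ by $p_1$ through grow steps and by $p_2$ through shrink steps. Then there are at most $2p_1$ targets of the first kind and at most $p_2+1$ of the second. Since $p_1+p_2\le K^2-1$, the list has fewer than $2K^2$ edges. It therefore represents every target of $u$.

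Now let $uv$ be pending at the end of the round, with $u\in U$ outer. If $v$ was unreached at the start, then $uv$ is listed, which is impossible. If $v$ was outer at the start, then $v\in W$. So the list of $u$ contains an edge $uv'$ with $v'\in W$ in the same blossom as $v$. That edge is also pending, which is again impossible.

Thus $v$ was inner at the start. Since $uv$ is live, $v$ is now outer, and so $v\in W\setminus D_0\subseteq U$. Exchanging the roles of $u$ and $v$ shows that $u$ was also inner at the start. ∎

The lists may thus miss edges between two inner vertices. We show that recovering these edges costs only a logarithmic factor.

**Proposition 5.5** (Complexity of Algorithm 4). *Unless it augments, Algorithm 4 ends with no pending edge. If $j$ of its completed rounds are not quiet, it makes at most $(j+1)(L+3)$ passes.*

*Proof.* Unless the algorithm augments, its last round is quiet and changes nothing. A live edge has no inner endpoint, so Lemma 5.4 shows that no edge is pending.

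For round $i$, let $\beta_i$ be the number of blossoms at its end that contain a vertex that was inner at its start. We claim that if rounds $i$ and $i+1$ are both quiet, then

$$
\beta_{i+1}\le\beta_i/2. \tag{5.2}
$$

Let $E'$ be the set of edges that are pending between the two rounds, and let $S'$ be the set of their endpoints. By Lemma 5.4, each edge of $E'$ joins two different blossoms counted by $\beta_i$. In particular, all vertices of $S'$ are outer.

By (M), an edge processed in round $i+1$ either belongs to $E'$ or has an endpoint that became outer during that round. So Lemma 5.3 applies to round $i+1$, with $S'$ in place of $S_0$. It shows that each blossom counted by $\beta_{i+1}$ contains an endpoint of some $e\in E'$.

By Lemma 5.4 for round $i+1$, the edge $e$ is no longer pending. Both its endpoints are outer and in $W$, so they now lie in the same blossom. That blossom therefore contains two blossoms counted by $\beta_i$, which proves (5.2).

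If a quiet round leaves a pending edge, then $2\le\beta_i\le n$. By (5.2), at most $L$ consecutive quiet rounds can do so. Once no edge is pending, the next round ends the loop. Thus there are at most $L+2$ consecutive quiet rounds, and the pass bound follows. ∎

### 5.3. Outer-iteration complexity

We now connect the search to the pages. Consider step 3(b) of a slow iteration. Let $(D_0,A_0,C_0)$ be the sets at the start of its epoch, and let $(D,A,C)$ be the current sets. Define the *active region*

$$
Z=(C_0\setminus C)\ \cup\ \bigcup\{B:\ B\text{ is a current blossom that meets }S_0\}. \tag{5.3}
$$

**Lemma 5.6.** *The active region is thin, contains $D\setminus D_0$, and satisfies $|Z\setminus D_0|\le2K^5$. Moreover, $|U|=O(K^5L)$.*

*Proof.* Both states have frontiers of size less than $K^2$. So in either state a matching $N$ has fewer than $K^2$ live edges. Put $d=\nu-|N|$.

Every edge of $\delta(Z)$ lies in $\delta(C_0)$, in $\delta(C)$, or in $\delta(B)$ for one of the fewer than $K^2$ blossoms in (5.3). Applying (5.1) to both states gives

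$$
|N\cap\delta(Z)|\le2(K^2+d)+2(K^2+d)+K^2 .
$$

Hence $Z$ is thin.

Since $S_0$ is a frontier at the start of the epoch, (M) shows that the hypothesis of Lemma 5.3 holds throughout the epoch. So every vertex of $D\cap A_0$ lies in a blossom meeting $S_0$. Every vertex of $D\cap C_0$ lies in $C_0\setminus C$. Thus $D\setminus D_0\subseteq Z$.

Step 3(a) ensures that $|D\setminus D_0|<K^5$. Any other vertex of $Z\setminus D_0$ lies in $A\cap C_0$, and its mate lies in $D\setminus D_0$. So $|Z\setminus D_0|\le2K^5$.

Finally, each open page meets $Z$, so it is either contained in $Z$ or split by $Z$. By Theorem 4.3(1),

$$
|U|\le K^2+2K^5+K^2\cdot26K^3L=O(K^5L).\qquad\blacksquare
$$

**Theorem 5.7** (Pass complexity of one search). *Let $f=\nu-|M|\le K$ and $\bar f=\max\{f,1\}$. Algorithm 3 augments $M$ if $f\ge1$, and returns the Gallai–Edmonds decomposition if $f=0$. It uses $O(nL^2)$ bits, polynomial time, and*

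$$
O\big(K^5L^2+K^6L/\bar f\big)\ \text{passes}.
$$

*Proof.* Every iteration except the last increases $|D|$, so the search terminates. If it returns in step 2, the empty set is a frontier. Correctness therefore follows from Fact 5.1. By Lemma 5.6, the lists hold at most $2K^2|U|=O(nL)$ edges, which gives the memory bound.

*A path that always contains a live edge.* We choose a path $P$, used only in the analysis. It will have at most $6K^6/\bar f$ external edges and will contain a live edge in every state before the last step of the search.

Suppose first that $f\ge1$, and let $M^*$ be a maximum matching. The set $M\triangle M^*$ contains $f$ vertex-disjoint augmenting paths. By Theorem 4.3(2), they have at most $6K^6$ external edges in total. Let $P$ be one with the fewest. For $N=M\triangle P$ we have $|N|=|M|+1$, so (5.1) forces $\ell\ge1$ in every state. No edge of $M$ is ever live, so $P$ contains a live edge.

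Suppose next that $f=0$. If the search processes no edge, it takes one pass. Otherwise, let $v$ become outer in its last step, and let $P$ be an even alternating path from an exposed vertex to $v$. Then $N=M\triangle P$ is a maximum matching that exposes $v$. By Theorem 4.3(2), $P$ has at most $6K^6$ external edges. Before the last step we have $m\ge1$ in (5.1), so again $P$ contains a live edge.

In both cases, Theorem 4.3(3) shows that $P$ meets at most

$$
q=K^5+1+6K^6/\bar f
$$

pages.

*Counting the slow iterations.* Consider two consecutive slow iterations in the same epoch. The later one processes an edge, so $P$ contains a live edge at the end of the earlier one. By Proposition 5.5, this edge is not pending, so it has an outer endpoint outside $W$. The page of that endpoint was not open, and it becomes open in the later iteration. Open pages remain open within an epoch.

So the number of slow iterations is at most the number of epochs plus the number of pairs (epoch, page) in which the page meets $P$ and is opened in that epoch. There are at most $K^2+1$ epochs.

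For each epoch, take the active region $Z$ at its last slow iteration. Every page opened in the epoch is split by $Z$ or contained in $Z$. By Lemma 5.6 and Theorem 4.3(1), at most $26K^3L$ pages per epoch are split.

A given page can be both opened and contained in $Z$ in at most two epochs. After the first such epoch, it has no unreached vertex. In the second, it is therefore disjoint from $C_0$, so (5.3) shows that all its vertices are outer. In every later epoch it lies inside $D_0$ and is not opened.

The number of slow iterations is thus at most

$$
(K^2+1)(1+26K^3L)+2q=O\big(K^5L+K^6/\bar f\big). \tag{5.4}
$$

*Counting the passes.* Every other iteration, except the last, increases $|D|$ by at least $K^2$. So there are at most $K^5+1$ of them. For the same reason, at most $K^5$ completed rounds in the whole search are not quiet. By Proposition 5.5, all calls to Algorithm 4 together make at most $L+3$ times the sum of $K^5$ and (5.4) passes. Adding one sweep per iteration gives the stated bound. ∎

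## 6. Overall pass complexity

We can now assemble the complete method.

**Algorithm 5:** Exact maximum matching

1. Compute $M=\mathrm{Approx}(w,K^{-6})$ with $w\equiv1$.
2. Compute the pages by Algorithm 2.
3. Call $\mathrm{Search}(M)$ repeatedly, updating $M$ after each augmentation, until a call returns the Gallai–Edmonds decomposition.

**Theorem 6.1** (Overall pass complexity of exact matching). *On any $n$-vertex graph, Algorithm 5 uses $O(n^{6/7}\log^3n)$ passes, $O(n\log^2n)$ bits of memory and polynomial time. It aborts with probability at most $1/n$. Whenever it does not abort, it returns a maximum matching and the Gallai–Edmonds decomposition.*

*Proof.* There are at most $KL+2$ calls to Algorithm 1. Each draws its ranks after its weights are fixed. By Theorem 3.4, the probability that any of them aborts is at most $2(KL+2)n^{-3}\le1/n$.

Step 1 takes $O(K^6L^2)$ passes, and (3.3) gives $\nu-|M|\le K^{-6}\nu\le K$. Step 2 takes $O(K^6L^3)$ passes by Theorem 4.3.

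The properties in Theorem 4.3 do not depend on $M$, so Theorem 5.7 applies to every call in step 3. Each value $f\in\{0,\dots,K\}$ occurs at most once. Step 3 therefore takes

$$
\sum_{f=0}^{K}O\!\left(K^5L^2+\frac{K^6L}{\max\{f,1\}}\right)=O\big(K^6L^2\big)
$$

passes. Since $K^6=n^{6/7}$, the pass bound follows. The bounds on memory and time hold for each of the three steps. ∎

**Remark 6.2.** The order of the edges may change from one pass to the next. The algorithm never returns a wrong answer, because randomness is used only to keep the sets $H(\pi)$ small.

## 7. Conclusions

We have shown that an exact maximum matching in a general graph can be computed in $\tilde O(n^{6/7})$ semi-streaming passes. The method separates passes from in-memory work and lets the inner loop run until a computable test shows that it can do no more. The main structural fact is that a slow blossom search is confined to a region that every nearly maximum matching crosses only a few times.

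We do not claim that the exponent $6/7$ is optimal, and Theorem 6.1 covers only the cardinality problem. Closing the gap to the bipartite bounds and treating polynomially bounded weights are left open.

## References

[1] K. J. Ahn and S. Guha. Access to data and number of iterations: dual primal algorithms for maximum matching under resource constraints. *ACM Trans. Parallel Comput.*, 4(4), 2018.

[2] S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. *TheoretiCS*, 2025. arXiv:2307.02968.

[3] S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, and K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. In *SODA*, 2022. arXiv:2011.03495.

[4] M. Bellare and J. Rompel. Randomness-efficient oblivious sampling. In *FOCS*, 1994.

[5] J. van den Brand, Z. Song, and A. Weng. Computing flows in subquadratic space. arXiv:2605.09547, 2026.

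[6] B. Chazelle and E. Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. *Discrete Comput. Geom.*, 4, 1989.

[7] J. Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: a unified framework. arXiv:2611.02105, 2026.

[8] K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 42(2), 1995.

[9] J. Edmonds. Paths, trees, and flowers. *Canad. J. Math.*, 17, 1965.

[10] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards*, 69B, 1965.

[11] J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, and J. Zhang. On graph problems in a semi-streaming model. *Theoret. Comput. Sci.*, 348, 2005.

[12] M. Fischer, S. Mitrović, and J. Uitto. Deterministic $(1+\varepsilon)$-approximate maximum matching with $\mathrm{poly}(1/\varepsilon)$ passes in the semi-streaming model and beyond. In *STOC*, 2022.

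[13] Z. Galil. Efficient algorithms for finding maximum matching in graphs. *ACM Comput. Surv.*, 18(1), 1986.

[14] V. Guruswami and K. Onak. Superlinear lower bounds for multipass graph processing. In *CCC*, 2013.

[15] G. Hoppenworth, G. Z. Li, S. Mahabadi, and J. Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

[16] G. Lan. Gradient sliding for composite optimization. *Math. Program.*, 159, 2016.

[17] Q. Lin and Y. Xu. Inexact accelerated proximal gradient method with line search and reduced complexity for affine-constrained and bilinear saddle-point structured convex problems. arXiv:2201.01169, 2022.

[18] S. C. Liu, Z. Song, H. Zhang, L. Zhang, and T. Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. In *ICALP*, 2023. arXiv:2009.06106.

[19] L. Lovász and M. D. Plummer. *Matching Theory*. North-Holland, 1986.

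[20] A. McGregor. Finding graph matchings in data streams. In *APPROX-RANDOM*, 2005.

[21] T. Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718, 2026.
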